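# Categoricity from ω successive cardinals without the weak diamond

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that an abstract elementary class which is categorical and superstable in $\lambda^{+n}$ for every $n<\omega$ has exactly one model in every cardinal $\mu\ge\lambda$. Arbitrarily large models, tameness and uniqueness triples are not assumed. This removes the cardinal arithmetic from Shelah's categoricity transfer for ω-successful unidimensional good frames.

## 1. Introduction

### Known results

Write $\mathrm{WGCH}_\lambda$ for "$2^{\lambda^{+n}}<2^{\lambda^{+n+1}}$ for all $n<\omega$". Extending his work on $L_{\omega_1,\omega}$ [Sh83], Shelah proved the following in [Sh705, §12].

> Assume $\mathrm{WGCH}_\lambda$. If $\mathfrak s$ is an ω-successful good$^+$ λ-frame which is categorical in λ and weakly unidimensional, then its class is categorical in every $\mu\ge\lambda$.

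This is the transfer behind the final conclusion of [Sh705]. That conclusion says that, under $\mathrm{WGCH}_\lambda$, an abstract elementary class (AEC) which is categorical in λ and $\lambda^+$, has a model in $\lambda^{++}$, and has few models in each $\lambda^{+n}$, is categorical everywhere above λ.

The main later results are these.

- Shelah and Vasey [SV] developed the theory fully. To obtain higher-dimensional uniqueness they use the weak GCH or a strongly compact cardinal, and they ask whether this is necessary.
- Vasey [V19] classified the categoricity spectra of AECs with amalgamation and arbitrarily large models, assuming the weak GCH.
- In ZFC, upward transfers are known for tame classes [GV], [V18].
- A 2026 preprint of OpenAI [O] proves in ZFC that categoricity in unboundedly many cardinals implies categoricity on a tail. Its threshold comes with no numerical bound, and its hypothesis already supplies arbitrarily large models.

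Espíndola [E] has announced topos-theoretic transfers for classes with arbitrarily large models, which may overlap with Corollaries C and D below. We use neither [E] nor [O].

### New results

Everything below is proved in ZFC. Superstability in a single cardinal is recalled in §2.

**Theorem A.** *Let $K$ be an AEC and $\lambda\ge \mathrm{LS}(K)$. Suppose that for every $n<\omega$, $K$ is categorical in $\lambda^{+n}$ and $\lambda^{+n}$-superstable. Then for every $\mu\ge\lambda$, $K$ has exactly one model of cardinality μ and has amalgamation in μ. Moreover, $K$ is $\lambda^{+\omega}$-tame.*

**Corollary B.** *Shelah's theorem displayed above holds without $\mathrm{WGCH}_\lambda$.*

**Corollary C.** *Let $K$ have arbitrarily large models and let $\lambda\ge\mathrm{LS}(K)$. If $K$ is categorical and has amalgamation in each $\lambda^{+n}$, then $K$ is categorical in every $\mu\ge\lambda$.*

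Put $h(\chi)=\beth_{(2^\chi)^+}$ and $H_2=h(h(\mathrm{LS}(K)))$.

**Corollary D.** *An AEC with amalgamation which is categorical in one successor cardinal above $H_2^{+\omega}$ is categorical in every $\mu\ge H_2$.*

Finitely many $n$ do not suffice in Theorem A, by the Hart–Shelah examples [HS], [BK]. Nor can superstability simply be dropped. Under Martin's axiom with $2^{\aleph_0}>\aleph_\omega$, Shelah's example [Sh88, §6] is categorical in every $\aleph_n$ and has no model larger than the continuum. We do not remove $\mathrm{WGCH}_\lambda$ from the results of [Sh705] on frames that are not unidimensional.

### Method

Shelah uses the weak diamond to pass from uniqueness of $(m-1)$-dimensional cubes of models in size $\nu^+$ to uniqueness of $m$-dimensional cubes in size ν. We replace it by three steps.

1. A club argument gives uniqueness up to an automorphism of any one facet.
2. Automorphisms of different facets commute. This forces the ambiguity to vanish for every embedding of a boundary that extends to a sufficiently larger boundary.
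3. A construction of length ω shows that every embedding so extends.

These steps are in §5. Sections 3 and 4 build the geometry they need. Minimal types and Vaughtian pairs are used as in [Sh394] and [GV], and the final induction on cardinals follows [Sh83]. The idea that excellence can be automatic appears, for quasiminimal classes, in [BHHKK].

## 2. Preliminaries

Embeddings are $K$-embeddings, types are Galois types, and categoricity includes existence. Standard background is in [Sh09, II §1].

A model $N\ge M$ is *universal over* $M$ if every extension of $M$ of size $|M|$ embeds into $N$ over $M$. A *universal chain* is an increasing continuous chain in some $K_\nu$ with each $M_{i+1}$ universal over $M_i$. For regular ν, a model is *limit over* $M\in K_\nu$ if it is the union of a universal chain of length ν starting at $M$. The usual back-and-forth gives:

**(BF)** Given two universal chains of the same limit length, any isomorphism of their first terms extends to an isomorphism of their unions which makes the chains cofinal in each other.

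For $M\le N$ in $K_\nu$, a type $r\in S(N)$ *does not split over* $M$ if $f(r{\restriction}N_1)=r{\restriction}N_2$ whenever $M\le N_1,N_2\le N$ and $f:N_1\cong_M N_2$. Suppose $M\le M'\le N$ and $M'$ is universal over $M$. Then two such types that agree on $M'$ are equal, as one sees by embedding $N$ into $M'$ over $M$. We call this *weak uniqueness*.

The class $K$ is *ν-superstable* if:

- $K_\nu$ is nonempty and has amalgamation, joint embedding and no maximal models;
- $|S(M)|\le\nu$ for all $M\in K_\nu$;
- for every universal chain $(M_i)_{i\le\delta}$ in $K_\nu$ with δ a limit ordinal, every type over $M_\delta$ does not split over some $M_i$.

**We assume the hypotheses of Theorem A until its proof is complete.** Call a model *small* if its size is some $\lambda^{+n}$.

For $\nu=\lambda^{+n}$, stability and amalgamation give universal extensions in $K_\nu$. By categoricity, every model of size $\nu^+$ is therefore universal over each submodel of size ν. Any two models of size $\nu^+$ are isomorphic over a common submodel of size ν.

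Fix a model $\mathfrak C$ of size $\lambda^{+\omega}$, obtained as the union of a chain. Iterating the last observation shows that every isomorphism between small submodels of $\mathfrak C$ extends to an automorphism. Also, every small extension of a small submodel embeds into $\mathfrak C$ over it. *Conjugate* means conjugate under $\mathrm{Aut}(\mathfrak C)$.

A type $q\in S(Q)$ is *minimal* if it has exactly one nonalgebraic extension, written $q|M$, over each $M\ge Q$ of size $|Q|$.

**Lemma 2.1.** *Let $\nu=\lambda^{+n}$.*

(a) *Every nonalgebraic type over a model of size ν has a minimal extension over a model of size ν.*

(b) *If $Q\in K_\nu$, $q\in S(Q)$ is minimal and $Q\le M<N$, then some element of $N\setminus M$ realizes $q$.*

(c) *If $n\ge1$ and $(M_j)_{j\le\nu}$ is strictly increasing and continuous in $K_\nu$, then $M_\nu$ is limit over $M_0$.*

*Proof.* Let $M\in K_\nu$ and let $r\in S(M)$ be nonalgebraic. Let $N$ be the union of a universal ω-chain starting at an extension of $M$. By categoricity, $M$ is itself the union of a universal chain $(M_k)_{k<\omega}$, and $r$ does not split over some $M_k$. By (BF) there is $f:M\cong N$ over $M_{k+1}$. By weak uniqueness, $f(r)$ extends $r$.

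Thus nonalgebraic types have nonalgebraic extensions over every larger model of size ν. It also follows that if $q$ is minimal, then any two types $q|M$ and $q|M'$ are conjugate, since both are conjugate to a suitable $q|N$.

(a) Otherwise build a universal chain $(M_k)_{k<\omega}$ and increasing nonalgebraic types $r_k\in S(M_k)$ such that $r_k$ has two nonalgebraic extensions over $M_{k+1}$. For $k\ge1$, weak uniqueness lets us choose $r_{k+1}$ to split over $M_{k-1}$. An increasing ω-chain of types has a common extension. This extension splits over every $M_k$, a contradiction.

(b) By Löwenheim–Skolem we may assume $M,N\in K_\nu$. If the claim fails, then by conjugacy every $M'\ge Q$ of size ν has a proper extension with no new realization of $q$. Iterating $\nu^+$ times from $Q$ gives a model of size $\nu^+$ omitting $q$, which is impossible.

(c) Fix a minimal $q\in S(M_0)$. Build a universal chain $(N_j)_{j\le\nu}$ with $N_0=M_0$, and increasing embeddings $f_j:M_j\to N_j$ with $f_0=\mathrm{id}$.

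At stage $j$, bookkeeping may present a realization $b\in N_j$ of $q$. If $b\notin f_j(M_j)$, use (b) to choose a realization $b'\in M_{j+1}\setminus M_j$. By minimality we can amalgamate so that $f_{j+1}(b')=b$. In the end $f_\nu(M_\nu)$ contains every realization of $q$ in $N_\nu$. By (b), $f_\nu$ is onto. ∎

## 3. A pregeometry

Fix $M_\circ\le\mathfrak C$ of size λ and a minimal $p\in S(M_\circ)$. Models now contain $M_\circ$ and maps fix it. Let $D(M)$ be the set of realizations of $p$ in $M$, and let $D=D(\mathfrak C)$. By Lemma 2.1(b), $D(M)$ grows in every proper extension. Hence $|D(M)|=|M|$ whenever $|M|>\lambda$.

For $M\le\mathfrak C$ of size λ and finite $A\subseteq D$, put
$$\mathrm{cl}_M(A)=D\cap\bigcap\{N\le\mathfrak C:\ |N|=\lambda,\ M\cup A\subseteq N\}.$$
This increases with $M$. For $|M|=\lambda^+$, let $\mathrm{cl}_M(A)$ be the union of the sets $\mathrm{cl}_{M'}(A)$ over all $M'\le M$ of size λ. Extend both operators to infinite sets by finite character. A tuple $(a_1,\dots,a_k)$ from $D$ is *generic over* $M$ if $a_i\notin\mathrm{cl}_M(a_1,\dots,a_{i-1})$ for all $i$.

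**Lemma 3.1.**

(a) *Each $\mathrm{cl}_M$ is a pregeometry. If $|M|=\lambda$, then generic tuples of equal length are conjugate over $M$.*

(b) *Let $(M_i)_{i<\lambda^+}$ be increasing and continuous in $K_\lambda$, with union $M$ of size $\lambda^+$. For club many δ, every tuple generic over all $M_i$ with $i<\delta$ is generic over $M_\delta$.*

(c) *A tuple generic over every member of an increasing chain in $K_{\lambda^+}$ of length $<\lambda^{++}$ is generic over the union.*

(d) *Let $(M_i)_{i<\lambda^+}$ be increasing and continuous in $K_\lambda$, and let $\bar a_i\in M_{i+1}$ be generic over $M_i$. For every $N$ of size λ, all but boundedly many $\bar a_i$ are generic over $N$.*

(e) *There are $M<N$ of size $\lambda^+$ such that $\mathrm{cl}_N(A)=\mathrm{cl}_M(A\cup\{b\})$ for all $A\subseteq D$ and all $b\in D(N)\setminus M$.*

*Proof.* (a) Let $|M|=\lambda$, let $A$ be finite, and let $a,a'\notin\mathrm{cl}_M(A)$. Choose models $N,N'\supseteq M\cup A$ of size λ omitting $a,a'$ respectively, and choose $a''\in D$ outside both. By minimality, $a$ and $a'$ are both conjugate to $a''$ over $M\cup A$. Induction gives the corresponding statement for tuples.

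Of the pregeometry axioms only exchange needs proof. Suppose $b\in\mathrm{cl}_M(Aa)\setminus\mathrm{cl}_M(A)$ but $a\notin\mathrm{cl}_M(Ab)$. Take $N\supseteq M\cup A$ of size $\lambda^+$ and $a'\in D\setminus N$. For every $b'\in D(N)\setminus\mathrm{cl}_M(A)$, the pair $(b',a')$ is conjugate to $(b,a)$ over $M\cup A$. Thus $\mathrm{cl}_M(Aa')$ has $\lambda^+$ elements, which is absurd. The case $|M|=\lambda^+$ follows by taking directed unions.

(b) For each $k$ fix a $k$-tuple $\bar a^k$ generic over $M$. Take a model of size $\lambda^+$ containing $M$ and these tuples, and write it as the union of a continuous chain $(N_i)_{i<\lambda^+}$ in $K_\lambda$.

For club many δ, the model $N_\delta$ contains $M_\delta$ and all $\bar a^k$, and each element of $N_\delta\cap\mathrm{cl}_M(\bar a^k)$ lies in $\mathrm{cl}_{M_i}(\bar a^k)$ for some $i<\delta$. For such δ,
$$\mathrm{cl}_{M_\delta}(\bar a^k)=\bigcup_{i<\delta}\mathrm{cl}_{M_i}(\bar a^k).$$
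By (a), the same equality holds for every tuple generic over $M_\delta$. Apply it to the longest initial segment of the given tuple that is generic over $M_\delta$.

(c) This is clear for chains with a last member or of cofinality $\lambda^+$. Otherwise we may write the chain as $(H_j)_{j<\sigma}$ with $\sigma\le\lambda$ regular. Any submodel of size λ of its union lies in the union of a universal chain $(P_j)_{j<\sigma}$ in $K_\lambda$ with $P_0=M_\circ$ and $P_j\le H_j$.

Apply (b) to a universal chain starting at $M_\circ$, at a point δ of cofinality σ. By (BF), the conclusion transfers to $(P_j)$. So a tuple generic over every $H_j$ is generic over $\bigcup_jP_j$.

(d) Choose $M^+\le N^+$ of size $\lambda^+$ with $N^+$ universal over $M^+$. Write $N^+$ as the union of an increasing chain $(N_i^+)_{i<\lambda^+}$ in $K_\lambda$.

Construct an embedding $f:\bigcup_iM_i\to M^+$ as follows. At stage $i$, choose a tuple in $M^+$, of the length of $\bar a_i$, which is generic over a model of size λ containing $N_i^+\cup f(M_i)$. This is possible since $|D(M^+)|=\lambda^+$. By (a) and universality, extend $f$ to $M_{i+1}$ so that it sends $\bar a_i$ to this tuple.

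Extend $f$ to an automorphism of $\mathfrak C$. Composing with an automorphism over $M^+$, we may assume $f(N)\le N^+$. Then $f(N)\le N_i^+$ for all large $i$, which proves (d).

(e) For $M\le N$ and $c\in D(N)\setminus M$, call $(M,N,c)$ *tight* if $\bar a$ is generic over $N$ whenever $(\bar a,c)$ is generic over $M$.

Build continuous chains $M_i\le N_i$ in $K_\lambda$, for $i<\lambda^+$, with a fixed $c\in D(N_0)$ outside every $M_i$. At stage $i$ choose a nonempty $\bar a_i$ with $(\bar a_i,c)$ generic over $M_i$. If $(M_i,N_i,c)$ is not tight, choose $\bar a_i$ not generic over $N_i$. Let $M_{i+1}\supseteq M_i\cup\bar a_i$ omit $c$, and let $N_{i+1}\supseteq N_i\cup M_{i+1}$.

Suppose only boundedly many of these triples are tight. By (b) and Fodor's lemma, unboundedly many $\bar a_i$ are non-generic over a single $N_\beta$. This contradicts (d).

So unboundedly many triples are tight, and hence their union $(M,N,c)$ is tight. This says that $\mathrm{cl}_N(A)=\mathrm{cl}_M(Ac)$ for all $A$. By exchange, $c$ can be replaced by any $b\in D(N)\setminus M$. ∎

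Fix $M_*\le\mathfrak C$ of size $\lambda^+$. **From now on all models contain $M_*$ and all maps fix it.** Put
$$\mathrm{cl}=\mathrm{cl}_{M_*},\qquad \Theta=\{\lambda^{+n}:2\le n<\omega\}.$$
Models of the same size in Θ are still isomorphic.

For an arbitrary model $N$, we define $\mathrm{cl}$ on $D(N)$ by embedding small submodels into $\mathfrak C$. Submodels give closed subsets. If $|N|\ge\lambda^{++}$, then $D(N)$ has dimension $|N|$.

When we speak of closure, bases or dimension, each set stands for its set of realizations of $p$. We write $X\downarrow_ZY$ if $\dim(\bar x/Z\cup Y)=\dim(\bar x/Z)$ for every finite tuple $\bar x$ of such realizations in $X$. This relation is symmetric, monotone and transitive, and has finite character.

**Lemma 3.2.** *Let $\nu\in\Theta$.*

(a) *Every model $M$ of size ν has an extension $N$ with $\dim(N/M)=1$.*

(b) *Let $Q\le Q'$ have size ν, let $N\ge Q$ have size $\nu^+$, and let $X\subseteq N$ satisfy $\dim(N/Q\cup X)\ge\nu$. Then some embedding $f:Q'\to N$ over $Q$ satisfies $f(Q')\downarrow_QX$.*

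In particular, inside $\mathfrak C$ we can move $Q'$ over $Q$ to be independent from any set of size ν.

*Proof.* We argue by induction. Suppose either that $\nu=\lambda^+$ and $Q=M_*$, or that $\nu\in\Theta$, (a) holds at ν, and $Q\in K_\nu$. By Lemma 2.1(a) and categoricity over $M_\circ$, there is a minimal $q\in S(Q)$ extending $p$.

Let $M\ge Q$ have size ν. It has an extension as in Lemma 3.1(e) in the first case, and an extension of dimension one in the second. This extension realizes $q|M$. So every realization $b$ of $q|M$ lies in such an extension $M[b]$. We can choose $M[b]$ inside any model of size $\nu^+$ containing $M\cup\{b\}$.

Let $N\ge Q$ have size $\nu^+$. Let $(b_j)_{j<\theta}$, with $\theta\le\nu^+$, be realizations of $q$ in $N$ that are independent over $Q$. Inside $N$ we can form a continuous chain with $Q_0=Q$, $Q_{j+1}=Q_j[b_j]$ and
$$D(Q_j)=\mathrm{cl}(Q\cup\{b_i:i<j\})\qquad(j\le\theta).\tag{1}$$
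In the second case (1) is immediate by induction. In the first case one shows inductively that $\mathrm{cl}_{Q_j}(A)=\mathrm{cl}(A\cup\{b_i:i<j\})$ for $j<\nu^+$, using Lemma 3.1(c) at limits.

If instead we choose each $b_j\notin Q_j$ in $\mathfrak C$ as we go, we obtain a model of size $\nu^+$ with a basis over $Q$ consisting of realizations of $q$. Every $N$ as above is isomorphic to it over $Q$, so $N$ has such a basis too.

Apply (1) to this basis with one element removed. This gives (a) at $\nu^+$. For (b), apply (1) to ν members of the basis that are independent over $Q\cup X$. Then $Q_\nu\downarrow_QX$, and $Q_\nu$ is universal over $Q$ by Lemma 2.1(c). ∎

## 4. Cubes

Let $I$ be a set of size $m<\omega$. An *$I$-cube*, or *$m$-cube*, is a family $\mathbf M=(M_s)_{s\subseteq I}$ such that $M_s\le M_t$ for $s\subseteq t$, and which has a *basis*. A basis is a family of pairwise disjoint sets $B_s$, called *cells*, such that $\bigcup_{t\subseteq s}B_t$ is a basis of $D(M_s)$ for each $s$.

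The *top* of $\mathbf M$ is $M_I$. The *faces* are its restrictions to the sets $\mathcal P(t)$, and the *facets* are the faces with $|t|=m-1$. The *boundary* $\partial\mathbf M$ is the restriction to the proper subsets of $I$.

A *boundary in $\mathfrak C$* is the boundary of a cube whose top is a submodel of $\mathfrak C$. For a boundary $\mathbf S$, we write $S$ for the union of its models. An isomorphism of cubes, or of parts of cubes, is a compatible family of isomorphisms between corresponding models.

A cube or boundary is *full of size κ*, where $\kappa\ge\lambda^{++}$, if all its cells have size κ. We write $\mathbf M\le\mathbf N$ if $M_s\le N_s$ for all $s$ and a basis of $\mathbf M$ extends, cell by cell, to a basis of $\mathbf N$. Such an extension is *full* if all old cells, and all new parts of cells, have the same size κ. The same definitions apply to boundaries.

Thus a full extension of $m$-cubes is the same thing as a full $(m+1)$-cube. We write the boundary of the latter as $(\mathbf M,\mathbf S)$, where $\mathbf M$ is a facet and $\mathbf S$ is a full extension of $\partial\mathbf M$. Any facet can play the role of $\mathbf M$.

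In a cube, any choice of bases of $M_s$ over $\bigcup_{t\subsetneq s}M_t$ is a basis of the cube. Consequently extension is transitive, and the union of an increasing continuous chain of cubes is a cube extending each member. The same holds for boundaries.

**Lemma 4.1.**

(a) *Let $\lambda^{++}\le\nu<\kappa$. A full cube of size κ is the union of a continuous chain $(\mathbf M_\alpha)_{\alpha<\kappa}$, where $\mathbf M_\alpha$ is full of size $\nu+|\alpha|$ and each successor step is a full extension. We call this a filtration. Filtrations of two cubes can be chosen to respect a given isomorphism of their boundaries.*

(b) *For $m\ge1$ and $\nu\in\Theta$ there is an $m$-cube whose boundary is full of size ν and whose top cell is empty. Enlarging its top gives a full $m$-cube of size ν.*

*Proof.* (a) Take a continuous chain of elementary submodels $X_\alpha$ of a large $H(\chi)$. Require that they contain all the data, a basis, and an expansion given by the presentation theorem. Require also $|X_\alpha|=\nu+|\alpha|$, $\nu\cup\alpha\subseteq X_\alpha$ and $X_\alpha\in X_{\alpha+1}$. Intersect every model and every cell with $X_\alpha$.

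(b) For $m=1$ take $(M,M)$. Given an example for $m$ in size $\nu^+$, use Lemma 3.2(a) to enlarge its top so that the top cell $C$ has size ν. Intersect this cube with $X_0\in X_1$ as above, both of size ν, with $C\subseteq X_0$. The two intersections form the required $(m+1)$-cube. ∎

We consider three statements. In the last two, $m\ge1$ and everything lies in $\mathfrak C$.

- **Uniq$_m(\kappa)$.** Every isomorphism between the boundaries of two full $m$-cubes of size κ extends to the cubes.
- **Conj$_m(\nu)$.** Any two full $m$-boundaries of size ν are conjugate.
- **Hull$_m(\nu)$.** Let $\mathbf S\le\mathbf S'$ be full $m$-boundaries of size ν; the extension need not be full. Let $P\supseteq S$ be a model of size ν with $P\downarrow_SS'$. Let $C\subseteq D$ have size at most ν and be independent over $P\cup S'$. Then $C$ is independent over some model of size ν containing $P\cup S'$.

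By categoricity, Uniq$_0$ and Conj$_1$ hold throughout Θ. If Uniq$_k(\kappa)$ holds for all $k<m$, then isomorphisms of full $m$-boundaries of size κ can be built one face at a time.

**Lemma 4.2.** *For $\nu\in\Theta$, Conj$_m(\nu)$ and Conj$_m(\nu^+)$ imply Hull$_m(\nu)$.*

*Proof.* Call a pair $(\mathbf S,P)$ *good* if the conclusion of Hull$_m(\nu)$ holds for it, for all $\mathbf S'$ and $C$.

*Step 1: for every pair $(\mathbf S,P)$ there is a full extension $\mathbf S'$ of $\mathbf S$ with $P\downarrow_SS'$.*

A full $(m+1)$-cube exists. So by Conj$_m(\nu)$ there are a model $P'\supseteq S$ and a full extension $\mathbf S'$ with $P'\downarrow_SS'$. Move a model containing $P'\cup S'$ over $P'$ so that it is independent from $P$.

*Step 2: some pair $(\mathbf S,P)$ with $\dim(P/S)>0$ is good.*

Suppose not. Build an increasing continuous chain of pairs $(\mathbf S_\alpha,P_\alpha)_{\alpha<\nu^+}$ with $\dim(P_0/S_0)>0$. At stage α:

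- let $\mathbf S'_\alpha$ and $C_\alpha$ witness that the pair is not good;
- take a model $P'_\alpha\supseteq P_\alpha\cup S'_\alpha\cup C_\alpha$;
- by Step 1, take a full extension $\mathbf S_{\alpha+1}$ of $\mathbf S'_\alpha$ with $P'_\alpha\downarrow_{S'_\alpha}S_{\alpha+1}$;
- take a model $P_{\alpha+1}\supseteq P'_\alpha\cup S_{\alpha+1}$.

Transitivity gives $P_\alpha\downarrow_{S_\alpha}S_\beta$ for $\alpha\le\beta$. So $\dim(P_\alpha/S_\alpha)$ stays positive and the construction continues. Let $\mathbf S$ and $P$ be the unions. Then $\mathbf S$ is full of size $\nu^+$, and each $C_\alpha$ is independent over $P_\alpha\cup S$.

By Lemma 4.1(b) and Conj$_m(\nu^+)$, there is a model $H^0\supseteq S$ with $D(H^0)=\mathrm{cl}(S)$. By Lemma 3.2(a), extend it to a strictly increasing continuous chain $(H^j)_{j\le\nu^+}$ with
$$D(H^j)=\mathrm{cl}(S\cup\{b_i:i<j\}).$$
The union is universal over $H^0$ by Lemma 2.1(c). Moving the chain over $H^0$, we may assume that the union contains $P$.

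Each finite tuple of $b_i$'s is independent from $P$ over some $S\cup P_\alpha$. Hence for club many δ,
$$P_\delta\subseteq H^\delta\qquad\text{and}\qquad\{b_i:i<\delta\}\downarrow_{S\cup P_\delta}P.$$
For such δ, the set $C_\delta$ is independent over $H^\delta$. A submodel of $H^\delta$ of size ν containing $P_\delta\cup S'_\delta$ contradicts the choice of $C_\delta$.

*Step 3: the case $m=1$.*

The following holds by induction on $j$, using goodness at successors and finite character at limits. All its models have size ν.

> (†) Let $(P^j)_{j\le\ell}$, with $\ell<\nu^+$, be a continuous chain in which each $(P^j,P^{j+1})$ is good. Let $B_j$ be a basis of $P^{j+1}$ over $P^j$. Suppose $H^0\ge P^0$, $|C|\le\nu$, and the disjoint union $C\cup\bigcup_jB_j$ is independent over $H^0$. Then there is a continuous chain of models $H^j\ge P^j$ such that $C\cup\bigcup_{i\ge j}B_i$ is independent over $H^j$.

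Let $S,S',P,C$ be given. By Step 2 and categoricity, there is a strictly increasing continuous chain $(P^j)_{j\le\nu}$ of good steps with $P^0=S$. Its union is universal over $S$, so we may assume $P\le P^\nu$. Moving it over $P$, we may also assume $P^\nu\downarrow_P(S'\cup C)$. Then (†) applies with $H^0=S'$, and $H^\nu$ is the required model.

Thus Hull$_1$ holds throughout Θ.

*Step 4: arbitrary $m$.*

Let $\mathbf S,\mathbf S',P,C$ be given. By Step 2 and Conj$_m(\nu)$, some pair $(\mathbf S,P^*)$ is good. Take $N\supseteq P\cup P^*$ of size ν. Moving $N$ and $P^*$ over $P$, arrange that $N\downarrow_P(S'\cup C)$.

Let $B$ be a basis of $N$ over $P^*$. Then $P^*\downarrow_SS'$, and $B\cup C$ is independent over $P^*\cup S'$. By goodness, $B\cup C$ is independent over some model $H\supseteq P^*\cup S'$. Now apply Hull$_1(\nu)$ to the extension $P^*\le H$, the model $N$ and the set $C$. ∎

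An isomorphism between boundaries in $\mathfrak C$ is *elementary* if an automorphism of $\mathfrak C$ induces it.

**Lemma 4.3.** *Let $\nu\in\Theta$ and assume Hull$_m(\nu)$.*

(a) *The top of a full $m$-cube of size $\nu^+$ is limit over a submodel containing the boundary.*

(b) *Every elementary isomorphism between the boundaries of two such cubes extends to the cubes.*

*In particular, Uniq$_1(\nu^+)$ holds for all $\nu\in\Theta$.*

*Proof.* (a) Let the cube have top $N\le\mathfrak C$ and boundary $\mathbf S$. Take a filtration in size ν, with tops $N_\beta$ and boundaries $\mathbf S_\beta$.

For $i<\nu^+$ we construct increasing ordinals $\beta_i$, continuous chains $(P_i^j)_{j\le i}$ of submodels of $N$ of size ν, and elements $c_i$. We require that $P_i^j$ increases with $i$, and that
$$S_{\beta_i}\subseteq P_i^0,\qquad N_{\beta_i}\subseteq P_i^i,\qquad P_i^i\downarrow_{S_{\beta_i}}S,\qquad c_j\in D(P_i^{j+1})\setminus P_i^j\quad(j<i).$$
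Start with $\beta_0=0$ and $P_0^0=N_0$, and take unions at limits.

Given stage $i$, choose $\gamma>\beta_i$ with $P_i^i\subseteq N_\gamma$. Let $B_j$ be a basis of $P_i^{j+1}$ over $P_i^j$ containing $c_j$. Then $\bigcup_jB_j$ is independent over $P_i^0\cup S_\gamma$. By Hull$_m(\nu)$, Hull$_1(\nu)$ and (†), there is a continuous chain $H^j\supseteq P_i^j\cup S_\gamma$, for $j\le i$, with $c_j\notin H^j$ for $j<i$.

Let $H^{i+1}$ be a proper extension of $H^i$, of size ν, containing $N_\gamma$. Since $\dim(N/N_\gamma\cup S)=\nu^+$, Lemma 3.2(b) gives an embedding $f:H^{i+1}\to N$ over $N_\gamma$ with $f(H^{i+1})\downarrow_{N_\gamma}S$. As $N_\gamma\downarrow_{S_\gamma}S$, we get $f(H^{i+1})\downarrow_{S_\gamma}S$. Put $\beta_{i+1}=\gamma$ and $P_{i+1}^j=f(H^j)$, and choose $c_i$.

Finally let $P^j=\bigcup_{i\ge j}P_i^j$. These models have size $\nu^+$ and form a strictly increasing continuous chain with union $N$. Since $S\subseteq P^0$, Lemma 2.1(c) gives (a).

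(b) We may assume that the boundaries coincide and the isomorphism is the identity. Let the tops be limit over $P_1,P_2\supseteq S$ respectively. Take a model that is limit over a model containing $P_1\cup P_2$. It is limit over each $P_i$, so by (BF) it is isomorphic over $S$ to both tops. ∎

## 5. Uniqueness in every dimension

**Lemma 5.1.** *Let $\nu\in\Theta$ and let $E\subseteq\mathcal P(I)$ be downward closed. Assume that all full $I$-cubes of size ν are isomorphic. Assume also that, in sizes ν and $\nu^+$, every isomorphism between the $E$-parts of two full $I$-cubes extends to the cubes.*

*Let $\mathbf M^i\le\mathbf N^i$, for $i=1,2$, be full extensions of size ν. Let $\theta:\mathbf N^1{\restriction}E\cong\mathbf N^2{\restriction}E$ carry $\mathbf M^1{\restriction}E$ onto $\mathbf M^2{\restriction}E$. Then θ extends to an embedding ψ of $\mathbf N^1$ into a full extension of $\mathbf N^2$ with $\psi(\mathbf M^1)=\mathbf M^2$.*

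*Proof.* We build two continuous chains $(\mathbf M_\alpha^i)_{\alpha<\nu^+}$ of full cubes of size ν, with increasing isomorphisms $\theta_\alpha$ between their $E$-parts. Start with the $\mathbf M^i$ and the restriction of θ.

At stage α, the hypotheses give isomorphisms $\phi_\alpha^i:\mathbf M^i\to\mathbf M_\alpha^i$ with $\theta_\alpha\phi_\alpha^1=\phi_\alpha^2\theta$ on the $E$-part. Extend $\phi_\alpha^i$ to an isomorphism from $\mathbf N^i$ onto an extension $\mathbf M_{\alpha+1}^i$ of $\mathbf M_\alpha^i$. Put $\theta_{\alpha+1}=\phi_\alpha^2\theta(\phi_\alpha^1)^{-1}$.

The unions are full of size $\nu^+$, so $\bigcup_\alpha\theta_\alpha$ extends to an isomorphism Ψ between them. For club many δ we have $\Psi(\mathbf M_\delta^1)=\mathbf M_\delta^2$. Choose two such ordinals δ and δ′ with $\delta'>\delta+1$. Extend $(\phi_\delta^2)^{-1}$ to an isomorphism ρ with domain $\mathbf M_{\delta'}^2$. Then $\psi=\rho\Psi\phi_\delta^1$ is as required. ∎

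Let Σ be a boundary in $\mathfrak C$. A *realization* of Σ is an isomorphism from Σ onto a boundary in $\mathfrak C$. Equivalently, it is a compatible family of embeddings into $\mathfrak C$ that sends a basis injectively to an independent set. Let $\mathcal T(\Sigma)$ be the set of realizations modulo $\mathrm{Aut}(\mathfrak C)$.

For a facet $\mathbf M$ of Σ, let $G_{\mathbf M}$ be the group of automorphisms of the top of $\mathbf M$ that fix $\partial\mathbf M$ pointwise. It acts on Σ, trivially on all the other models. It therefore acts on $\mathcal T(\Sigma)$ by precomposition. The actions belonging to different facets commute.

**Lemma 5.2.** *Let $m\ge2$ and $\nu\in\Theta$, and assume Uniq$_k$ at ν and $\nu^+$ for all $k<m$. Let Σ be a full $m$-boundary of size ν in $\mathfrak C$.*

(a) *For every facet $\mathbf M$, the group $G_{\mathbf M}$ is transitive on $\mathcal T(\Sigma)$. Hence Conj$_m(\nu)$ holds.*

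(b) *Write $\Sigma=(\mathbf M,\mathbf S)$, and let $\mathbf S'\le\mathbf S$ be a full extension of $\partial\mathbf M$. A realization of Σ which is elementary on $\Sigma'=(\mathbf M,\mathbf S')$ is elementary.*

(c) *If $\Sigma^+$ is a full extension of Σ in $\mathfrak C$, then every realization of $\Sigma^+$ is elementary on Σ.*

*Proof.* (a) Write $\Sigma=(\mathbf M,\mathbf S)$ and let $f^1,f^2$ be realizations. Complete their images to full $m$-cubes, and regard these as full extensions of $f^1(\mathbf M)$ and $f^2(\mathbf M)$. Apply Lemma 5.1 with $E$ the family of proper subsets, and with $\theta=f^2(f^1)^{-1}$ on $f^1(\mathbf S)$.

We may take the target of ψ inside $\mathfrak C$ and extend ψ to an automorphism. Then $\psi f^1$ and $f^2$ agree on $\mathbf S$ and have the same image on the top of $\mathbf M$. So $\psi f^1=f^2g$ for some $g\in G_{\mathbf M}$.

Any two full $m$-boundaries of size ν are isomorphic. By transitivity, an isomorphism between them can be corrected on one facet to become elementary. This gives Conj$_m(\nu)$.

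(b) Since $m\ge2$, there is a second facet. Its group is transitive and commutes with $G_{\mathbf M}$. Hence all points of $\mathcal T(\Sigma)$ have the same stabilizer in $G_{\mathbf M}$.

The identity of $\mathbf M$ extends face by face to an isomorphism $\Sigma'\cong\Sigma$. So $\mathcal T(\Sigma')$ and $\mathcal T(\Sigma)$ are isomorphic $G_{\mathbf M}$-sets, and all points of both have the same stabilizer. The restriction map $\mathcal T(\Sigma)\to\mathcal T(\Sigma')$ is equivariant and its domain is a single orbit. It is therefore injective.

(c) Write $\Sigma=(\mathbf M,\mathbf S)$ and $\Sigma^+=(\mathbf M^+,\mathbf S^+)$. Then $(\mathbf M,\mathbf S^+)$ is a full boundary, and $\partial\mathbf M^+\le\mathbf S^+$ is a full extension of $\partial\mathbf M$.

Let $f$ realize $\Sigma^+$. On $(\mathbf M,\partial\mathbf M^+)$, it is the restriction of a single embedding of the top of $\mathbf M^+$, so it is elementary there. By (b) it is elementary on $(\mathbf M,\mathbf S^+)$, and hence on Σ. ∎

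A statement holds *eventually* if it holds at all but finitely many $\nu\in\Theta$.

Fix $m\ge2$, and suppose that Uniq$_k$ holds eventually for each $k<m$. By Lemmas 5.2, 4.2 and 4.3, the following hold eventually: Conj$_m$, Hull$_m$, and both conclusions of Lemma 4.3 for full $m$-cubes. So does the following statement.

**(F)** *Every isomorphism between corresponding facets of two full $m$-cubes extends to the cubes.*

To see this, extend the isomorphism to the boundaries face by face. Correct it on a different facet so that it becomes elementary, and apply Lemma 4.3(b). In particular, eventually all full $m$-cubes of the same size are isomorphic.

**Lemma 5.3.** *Under this assumption, eventually the following holds. There is a chain $(\mathbf M_k\le\mathbf N_k)_{k<\omega}$ of full $(m+1)$-cubes of size ν in $\mathfrak C$, each a full extension of the preceding one. Writing $M_k$ and $\mathbf S_k$ for the top and boundary of $\mathbf M_k$, there are automorphisms $e_k$ of $\mathfrak C$ with*
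$$e_k{\restriction}M_k=\mathrm{id},\qquad e_k(S_{k+2})\subseteq S_{k+1}.$$

*Proof.* Call a full extension $\mathbf M\le\mathbf M'$ *absorbing* if every full extension of $\mathbf M$ embeds over $\mathbf M$ into $\mathbf M'$, with each model going into the corresponding model. We first show that every full $m$-cube of size ν has an absorbing extension.

Write the cube as a pair $(\mathbf X,\mathbf Z)$ of $(m-1)$-cubes with $\mathbf X\le\mathbf Z$. Choose a full extension $(\mathbf Y,\mathbf W)$ of it and a full extension $\mathbf W^*$ of $\mathbf W$. These exist by Lemma 4.1(b) and the uniqueness of full cubes of dimension at most $m$. We claim that $(\mathbf Y,\mathbf W^*)$ is absorbing.

Let $(\mathbf Y',\mathbf W')$ be another full extension of $(\mathbf X,\mathbf Z)$. Read the two $(m+1)$-cubes in the other direction, as full extensions
$$(\mathbf X,\mathbf Y')\le(\mathbf Z,\mathbf W'),\qquad(\mathbf X,\mathbf Y)\le(\mathbf Z,\mathbf W).$$
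By (F), Lemma 5.1 applies with $E$ the first facet and θ the identity of $\mathbf Z$. It embeds $\mathbf W'$ over $\mathbf Z$ into a full extension of $\mathbf W$, sending $\mathbf Y'$ onto $\mathbf Y$. By (F), that full extension is isomorphic to $\mathbf W^*$ over $\mathbf W$. This proves the claim.

Now take a full $(m+1)$-cube $\mathbf M\le\mathbf N$ of size $\nu^+$ in $\mathfrak C$, with a filtration in size ν. By uniqueness, $\mathbf M$ is also the union of a continuous chain of absorbing extensions. The two filtrations of $\mathbf M$ agree on a club.

Choose an increasing ω-sequence from this club. Then $\mathbf M_{k+1}$ is absorbing over $\mathbf M_k$, so $\mathbf M_{k+2}$ embeds into $\mathbf M_{k+1}$ over $\mathbf M_k$. Extend this embedding to an automorphism $e_k$. ∎

**Theorem 5.4.** *For every $m<\omega$, Uniq$_m$ holds eventually.*

*Proof.* We know this for $m\le1$. Let $m\ge2$ and assume it for all smaller dimensions. Take ν large enough for the preceding results, and take the chain of Lemma 5.3. Denote unions by the subscript ω, and put $\mathbf A_k=\partial\mathbf N_k$.

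By Conj$_m(\nu)$ and Lemma 4.3(b), it suffices to show that every realization $f$ of $\mathbf S_\omega$ is elementary. By Lemma 5.2(c), it suffices to extend $f$ to a realization of $\mathbf A_\omega$. The same lemma, applied to $\mathbf S_k\le\mathbf S_{k+1}$, shows that $f$ is elementary on each $\mathbf S_k$.

*Step 1: choosing automorphisms that approximate $f$.*

We choose automorphisms $h_k$ inducing $f$ on $\mathbf S_{k+1}$. The first one, $h_0$, is arbitrary. Given $h_k$, let $h'$ induce $f$ on $\mathbf S_{k+2}$, and put
$$g_k=(h')^{-1}h_k,\qquad h_{k+1}=h'e_k^{-1}g_ke_k.$$
The automorphism $g_k$ fixes $S_{k+1}$ pointwise, so $e_k^{-1}g_ke_k$ fixes $S_{k+2}$ pointwise. Hence $h_{k+1}$ induces $f$ on $\mathbf S_{k+2}$. Moreover,
$$\ell_k:=h_{k+1}^{-1}h_k=e_k^{-1}\cdot(g_k^{-1}e_kg_k).\tag{2}$$
The first factor in (2) fixes $M_k$ pointwise, and the second fixes $g_k^{-1}(M_k)$ pointwise. By Lemma 4.3(a), each of these two models is limit over a model containing $S_k$.

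Choose a model $R\supseteq M_\omega$ of size ν that is closed under all $e_k^{\pm1}$ and $g_k^{\pm1}$. So far we have not used the position of $\mathbf N_\omega$. By Lemma 3.2(b), move its top over $M_\omega$ to be independent from $R$. The new cells of $\mathbf N_k$ over $\mathbf M_k$ are independent over $M_\omega$, and hence over $R$. Thus
$$A_k\downarrow_{S_k}R\qquad(k<\omega).\tag{3}$$

*Step 2: some automorphism $\tilde\ell_k$ agrees with $\ell_k$ on $R$ and fixes $A_k$ pointwise.*

Both factors in (2) preserve $R$, so it is enough to treat each factor τ separately. There are models $S_k\subseteq P^-\le P\le R$ such that $P$ is limit over $P^-$ and τ fixes $P$ pointwise.

Let $C$ be a basis of $R$ over $P^-$. By (3), $P^-\downarrow_{S_k}A_k$ and $C$ is independent over $P^-\cup A_k$. By Hull$_m(\nu)$, there is a model $H\supseteq P^-\cup A_k$ of size ν with $H\downarrow_{P^-}R$.

We have $\dim(H/P^-)=\nu$ by (3), and $\dim(P/P^-)=\nu$ since $P$ is limit over $P^-$. So $P^-$, $H$ and $R$ form a full 2-boundary. The identity on $H$ together with τ on $R$ is a realization of it. This realization is the identity on the smaller full boundary formed by $P^-$, $H$ and $P$. By Lemma 5.2(b) in dimension 2, it is elementary. This proves Step 2.

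*Step 3: passing to the limit.*

Put $u_0=h_0$ and $u_{k+1}=u_k\tilde\ell_k^{-1}$. By (2) and induction, $u_k$ agrees with $h_k$ on $R$. Also $u_{k+1}$ agrees with $u_k$ on $A_k$. Therefore
$$u=\bigcup_{k<\omega}u_k{\restriction}A_k$$
is well defined and extends $f$.

On each model of $\mathbf A_\omega$, the map $u$ is the union of a chain of embeddings, so it is an embedding. On each finite set it agrees with an automorphism, so it preserves independence. Hence $u$ is a realization of $\mathbf A_\omega$, as required. ∎

## 6. Proofs of the main results

### Proof of Theorem A

We prove by induction on $\kappa\ge\lambda^{+\omega}$, for all $m$ simultaneously, that Uniq$_m(\kappa)$ holds and that a full $m$-cube of size κ exists.

Fix $m$. By Theorem 5.4, Lemma 4.1(b) and the induction hypothesis, there is $\nu\in\Theta$ such that at every cardinal in $[\nu,\kappa)$:

- Uniq$_k$ holds for all $k\le m+1$;
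- a full $(m+1)$-cube exists.

*Existence.* Every full $m$-cube with size in $[\nu,\kappa)$ has a full extension. A continuous chain of κ full extensions, starting in size ν, has a union that is full of size κ.

*Uniqueness.* Let θ be an isomorphism between the boundaries of full $m$-cubes $\mathbf M$ and $\mathbf M'$ of size κ. Take filtrations that start in size ν and respect θ. We build increasing isomorphisms $f_\alpha:\mathbf M_\alpha\to\mathbf M'_\alpha$ agreeing with θ.

The map $f_0$ comes from Uniq$_m(\nu)$, and we take unions at limits. At a successor step, $f_\alpha$ and $\theta{\restriction}\partial\mathbf M_{\alpha+1}$ form an isomorphism between the boundaries of the full $(m+1)$-cubes $\mathbf M_\alpha\le\mathbf M_{\alpha+1}$ and $\mathbf M'_\alpha\le\mathbf M'_{\alpha+1}$. It extends by Uniq$_{m+1}(\nu+|\alpha|)$. This completes the induction.

Every member of $K_\kappa$ contains a copy of $M_*$, by categoricity in $\lambda^+$, and is then a full 0-cube. So the case $m=0$ gives exactly one model of size κ.

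For amalgamation, take two extensions of size κ of a model $M\in K_\kappa$. Each can be enlarged to a full extension of $M$, and these are isomorphic over $M$ by Uniq$_1(\kappa)$.

For tameness, put $\mu=\lambda^{+\omega}$. Let $M\le N^-$ have size $\kappa>\mu$, and let $a,b\in N^-$ have the same type over every submodel of $M$ of size μ. Take $N$ full over $N^-$. As in Lemma 4.1(a), take a filtration of $(M,N)$ starting in size μ, such that $N_0^-=N_0\cap N^-$ is a model containing $a,b$ and $N_0$ is full over it.

There is an embedding $g$ of $N_0^-$ over $M_0$, with $g(a)=b$, into an extension $N'$ of $N_0^-$. We may take $N'$ full over both $N_0^-$ and $g(N_0^-)$. By Uniq$_1(\mu)$, the map $g$ extends to an automorphism of $N'$, and $N'\cong N_0$ over $N_0^-$. So some automorphism of $N_0$ over $M_0$ sends $a$ to $b$. By Uniq$_2$, it extends along the filtration to an automorphism of $N$ over $M$. Hence $a$ and $b$ have the same type over $M$. ∎

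### Proof of Corollary B

Let $K$ be the AEC generated by $\mathfrak s$. We use the following ZFC results of Shelah.

- For $\mathfrak s$ as in the corollary, the successor frame $\mathfrak s^{+n}$ has underlying class exactly $K_{\lambda^{+n}}$, and this class is categorical [Sh705, last claim of §3].
- The class of a good frame has amalgamation, joint embedding and no maximal models, and is stable [Sh09, II.2.1 and II.4.2].
- In a weakly successful frame, a type over the union of a continuous chain with brimmed successor steps does not split over some member of the chain [Sh705, §2].

By (BF), the last statement holds for all universal chains. So $K$ is $\lambda^{+n}$-superstable for each $n$, and Theorem A applies. ∎

### Proof of Corollary C

We use the Shelah–Villaveces theorem [ShVi] in the ZFC form of [BGVV]. It says: if $K$ has arbitrarily large models, $\nu\ge\mathrm{LS}(K)$, $K_\nu$ has amalgamation and no maximal models, and $K$ is categorical in $\nu^+$, then $K$ is ν-superstable.

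For $\nu=\lambda^{+n}$, the class $K_\nu$ has no maximal models because it is categorical and a larger model exists. So Theorem A applies. ∎

### Proof of Corollary D

Shelah [Sh394] proved that an AEC with amalgamation which is categorical in a successor $\Lambda\ge H_2$ is categorical throughout $[H_2,\Lambda]$. Such a class has arbitrarily large models, since $\Lambda\ge h(\mathrm{LS}(K))$. Apply Corollary C with $\lambda=H_2$. ∎
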